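\documentclass{siamart220329}
\usepackage{amsmath,amssymb,algorithmic}
\newsiamthm{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{An Optimal Quantum Algorithm for Linear Optimization, and a Quantum Interior Point Method without Condition Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the quantum query complexity of dense Linear Optimization (LO) at every precision.
For a normalized problem with $N$ variables and constraints, and in particular for a zero-sum game, we compute an $\epsilon$-optimal primal-dual pair in time $\tO(\min\{\sqrt N/\epsilon^2,\,N/\epsilon\})$.
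The best previous quantum bound was $\tO(\sqrt N/\epsilon^{2.5})$.
A matching lower bound shows that the query complexity is $\tilde\Theta(\min\{\sqrt N/\epsilon^2,\,N/\epsilon,\,N^2\})$.
The algorithm is a mirror descent method anchored on all dyadic time scales, which needs accurate matrix-vector products only rarely.
We then use it inside an inexact feasible Interior Point Method.
The resulting quantum algorithm solves Semidefinite Optimization problems with $m$ constraints and matrices of order $n$ in time $\tO((m+n)^{\omega-1}n^2)$ per bit of precision, with no condition number.
For $m=n$ this is $n^{3.25+o(1)}$, against $n^{3.5}$ for the best classical method known to us.
\end{abstract}

\section{Introduction}
Quantum algorithms for Linear Optimization (LO) fall into two families.
Quantum Interior Point Methods (QIPMs) solve Newton systems with quantum linear algebra \cite{KP20,ANTZ23}.
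The inexact feasible QIPM of Mohammadisiahroudi, Fakhimi, Wu, and Terlaky \cite{MFWT} converges despite the errors of the quantum solver, but its running time is polynomial in a condition number and in the size of the solutions.
Later work improves the dependence on the dimension and keeps a condition number \cite{MWSYT}.
Apers and Gribling \cite{AG26} remove the condition number when there are far more constraints than variables, and ask what is possible for square problems.
The second family consists of first-order methods, beginning with \cite{BS17,AGGW20}.
They need no condition number, but they have a high polynomial dependence on the precision.
Both families aim at the same question: by how much, and up to which precision, can a quantum computer accelerate LO?
To answer it, we fix the scale of the problem.

\begin{definition}[Normalized LO Problem]\label{def:LO}
Let $A\in[-1,1]^{m\times n}$, $b\in[-1,1]^m$, $c\in[-1,1]^n$, and $N=m+n$. The pair
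\[
\min\{c^Tx: Ax\ge b,\ x\ge0\},\qquad \max\{b^Ty: A^Ty\le c,\ y\ge 0\}
\]
is normalized if it has optimal solutions with $\|x^*\|_1\le1$ and $\|y^*\|_1\le1$.
An $\epsilon$-solution is a pair $(x,y)\ge0$, listed explicitly by its nonzero entries, with
\[
Ax\ge b-\epsilon e,\qquad A^Ty\le c+\epsilon e,\qquad c^Tx-b^Ty\le\epsilon,
\]
where $e$ is the all-one vector.
\end{definition}

Any solvable LO problem can be normalized by scaling, given bounds on its solutions.
For an $\epsilon$-solution, $b^Ty\le (Ax^*)^Ty\le c^Tx^*+\epsilon$, and similarly $c^Tx\ge b^Ty^*-\epsilon$. Both objective values are therefore within $2\epsilon$ of the optimum.

Zero-sum games are a special case.
For a payoff matrix $P$ with entries in $[-1,1]$ and value $v$, take $A=(P^T+2ee^T)/3$, $b=e/3$, and $c=e/3$.
Then $\|x^*\|_1=\|y^*\|_1=1/(v+2)\in[1/3,1]$, and dividing the two parts of an $\epsilon$-solution by their sums gives $\Oc(\epsilon)$-optimal strategies.

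We use the standard model.
A query returns one entry of the data and may be made in superposition.
Time counts queries, gates, and arithmetic operations. We assume a QRAM, that is, a memory that is written classically and read in superposition.
The notation $\tO$ hides factors polylogarithmic in the dimensions and in $1/\epsilon$, and $C$ denotes absolute constants that may change from line to line.

Classically, an $\epsilon$-optimal strategy can be found in time $\tO(N/\epsilon^2)$ \cite{GK95} or $\tO(N^2+N^{1.5}/\epsilon)$ \cite{CJST19}.
Quantum algorithms reached $\tO(\sqrt N/\epsilon^4)$ \cite{LCW19}, then $\tO(\sqrt N/\epsilon^3)$ \cite{AG19}, and then $\tO(\sqrt N/\epsilon^{2.5})$ \cite{BGJST23,GJLW23}, where the bound in \cite{BGJST23} has an additional term $\epsilon^{-3}$.
All of them pay for the quadratic gain in $N$ with a worse dependence on $\epsilon$ than the classical method.
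We show that this loss is avoidable, and that the exact answer is
\begin{equation}\label{eq:main}
\tilde\Theta\Big(\min\Big\{\frac{\sqrt N}{\epsilon^2},\ \frac N\epsilon,\ N^2\Big\}\Big)
\end{equation}
queries. For $\epsilon\ge1/N$ the same bound holds for time.
Thus, up to logarithmic factors, a quantum computer can avoid reading a square problem precisely when $\epsilon\gg1/N$.
Graven and Nannicini \cite{GN26} exhibit an obstacle to boosting sublinear-time solvers by iterative refinement. Our lower bound applies to every boosting scheme.

At high precision, a speedup must therefore come from the computation that follows reading the input.
We obtain one for Semidefinite Optimization (SDO).
Our QIPM halves the gap parameter at the cost of forming one dense Newton system, plus $\tO(n^{\omega+1})$ time, where $\omega$ is the exponent of matrix multiplication.
To our knowledge, it is the first quantum algorithm for general high-precision SDO that improves on the classical bounds \cite{JKLPS20,HJSTZ22} without a condition number.

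The method combines several known ideas.
The $1/\epsilon$ rate for bilinear problems is due to Nemirovski \cite{Nem04}.
Estimating differences from a reference point, and pulling the iterate toward that point, come from variance reduction \cite{CJST19,AM22}.
Summing estimates along a binary tree comes from private data analysis \cite{DNPR10,AFKT21}.
We remove bias by the randomization of \cite{RG15}, used for quantum estimates in \cite{SZ23}.
Drawing $K$ samples at cost $\sqrt{NK}$ follows \cite{AW22,Ham22,GJLW23}.
The new ingredient is an anchoring rule that bounds the squared movement of the iterates on all dyadic time scales at once.
With it, an estimate that is reused for $\ell$ steps needs only relative precision $1/\ell$.
A quantum computer delivers that precision at cost $\ell$, whereas classical sampling costs $\ell^2$.

The paper is organized as follows.
Section~\ref{sec:method} presents the anchored method and proves its convergence.
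Section~\ref{sec:quantum} gives two quantum implementations.
Section~\ref{sec:lower} proves the lower bound.
Section~\ref{sec:sdo} develops the QIPM for SDO, and Section~\ref{sec:conclusion} compares the results with earlier bounds.

\section{Inexact Anchored Method}\label{sec:method}
For an LO problem, put $z=(x,y)$ and
\[
F(z)=Bz+q,\qquad B=\begin{bmatrix}0&-A^T\\ A&0\end{bmatrix},\qquad q=\begin{pmatrix}c\\-b\end{pmatrix}.
\]
An $\epsilon$-solution is a vector $z\ge0$ with $F(z)\ge-\epsilon e$ and $q^Tz\le\epsilon$.
We describe the method in a setting that also covers SDO.

\subsection{Dyadic Anchors}
Let $\Kc$ be a closed convex cone with nonempty interior in a Euclidean space, and let $\|\cdot\|$ be a norm on that space with dual norm $\|\cdot\|_*$.
Let $F(z)=Bz+q$, where $B$ is skew-adjoint, $\|Bz\|_*\le\|z\|$, and $\|q\|_*\le2$.
Let $h$ be convex on $\Kc$, and let $\psi$ be convex on its interior, both differentiable in the interior. Put
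\[
D(u,z)=h(u)-h(z)-\ip{\nabla h(z)}{u-z}.
\]

The method makes $T=2^J$ steps.
For $t\ge1$, let $\ell_t=2^{\nu(t)}$ be the largest power of two dividing $t$, and let $t^-=t-\ell_t$.
The chain $\mathcal C(t)$ consists of the positive numbers among $t,t^-,(t^-)^-,\dots$.
For $t\le T$ it has at most $J+1$ elements, and
\begin{equation}\label{eq:chain}
r\in\mathcal C(t)\iff r\le t<r+\ell_r,\qquad\qquad \sum_{t=1}^T\ell_t\le (J+1)T .
\end{equation}
An interval $[a,b]$ is dyadic if $b-a$ is a power of two that divides $a$.
The anchors of step $t$ are the iterates at the left ends of the dyadic intervals that end at $t$.

\begin{algorithm}
\caption{Inexact Anchored Method}\label{alg}
\begin{algorithmic}[1]
\STATE Choose an interior point $z_0$ and a step size $\eta\in(0,1]$. Set $G_0\gets q$.
\FOR{$t=1,\dots,T$}
\STATE Let $z_t$ solve\quad $\eta\big(G_{t-1}+\nabla\psi(z_t)\big)+\sum_{j=0}^{\nu(t)}\big(\nabla h(z_t)-\nabla h(z_{t-2^j})\big)=0$.
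\STATE $g_t\gets$ an estimate of $B(z_t-z_{t^-})$
\STATE $G_t\gets G_{t^-}+g_t$
\ENDFOR
\RETURN $\bar z=\frac1T\sum_{t=1}^Tz_t$
\end{algorithmic}
\end{algorithm}

We measure the estimation errors by $\xi_t=\ell_t\big(g_t-B(z_t-z_{t^-})\big)$, so that
\begin{equation}\label{eq:G}
G_t=F(z_t)-Bz_0+\sum_{r\in\mathcal C(t)}\xi_r/\ell_r .
\end{equation}

\begin{assumption}\label{ass}
The following hold for some $\lambda\ge J+1$.
\begin{enumerate}
\item[(A1)] There is $z^*\in\Kc$ with $\|z^*\|\le4$ and $\ip{F(z)+\nabla\psi(z)}{z-z^*}\ge0$ for all interior $z$.
\item[(A2)] $\|z_0\|\le1/T$, and $D(u,z_0)\le C\lambda$ for all $u\in\Kc$ with $\|u\|\le5$.
\item[(A3)] $\|u-z\|^2\le C(1+\|u\|+\|z\|)D(u,z)$ and $\|z\|\le C(1+\|u\|+D(u,z))$.
\item[(A4)] Step 3 has an interior solution. If $\eta\|G_{t-1}\|_*\le1$, then this solution satisfies $\|z_t\|\le C(1+\max_j\|z_{t-2^j}\|)$.
\item[(A5)] Every martingale difference sequence $(\zeta_t)$ satisfies
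\[
\E\max_\tau\Big\|\sum_{t\le\tau}\zeta_t\Big\|_*^2\le C\lambda\sum_t\E\|\zeta_t\|_*^2 .
\]
\end{enumerate}
\end{assumption}

Property (A5) holds for the Euclidean norm. With $\lambda$ at least the logarithm of the dimension, it also holds for the $\ell_\infty$ norm and the spectral norm. This follows from the second moment inequality in \cite{JN08} and Doob's inequality.

\begin{lemma}\label{lem:orthant}
For a normalized LO problem, Assumption~\ref{ass} holds with $\Kc=\R^N_+$, the $\ell_1$ norm, $h(z)=\sum_i(z_i\ln z_i-z_i)$, $\psi=0$, $z_0=e/(NT)$, and $\lambda=\log_2(2NT)$. Moreover,
\begin{equation}\label{eq:chi}
\sum_i\frac{(u_i-z_i)^2}{u_i+z_i}\le2D(u,z).
\end{equation}
\end{lemma}
\begin{proof}
Take $z^*=(x^*,y^*)$. Then $F(z^*)\ge0$ and $q^Tz^*=0$, so skew-symmetry gives $\ip{F(z)}{z-z^*}=z^TF(z^*)\ge0$. This is (A1).
For (A2), $D(u,z_0)\le5\ln(5NT)+1$.

Inequality \eqref{eq:chi} holds termwise, because the second derivative of $s\ln s$ is at least $1/(u_i+z_i)$ between $u_i$ and $z_i$.
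The first part of (A3) follows by the Cauchy--Schwarz inequality.
Expanding $D(u,z/2)\ge0$ gives $\|z\|_1\le2D(u,z)+2\|u\|_1$, which is the second part.

Step 3 reads
\begin{equation}\label{eq:logstep}
\ln z_t=\frac1{\nu(t)+1}\Big(\sum_{j=0}^{\nu(t)}\ln z_{t-2^j}-\eta G_{t-1}\Big).
\end{equation}
If $\eta\|G_{t-1}\|_\infty\le1$, then $z_t$ is at most $3$ times the geometric mean of its anchors, and hence at most $3$ times their arithmetic mean. This gives (A4).
\end{proof}

\subsection{Convergence of the Anchored Method}
Define the dyadic variations
\[
V_\tau=\sum_{[a,b]}D(z_b,z_a),\qquad W_\tau=\sum_{[a,b]}\|z_b-z_a\|^2,
\]
where both sums run over the dyadic intervals contained in $[0,\tau]$.
Lemma~\ref{lem:energy} shows that the anchors keep $V_\tau$ small.
Lemma~\ref{lem:error} shows that $W_\tau$ controls the effect of using an outdated and noisy value of $F$.

\begin{lemma}\label{lem:energy}
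For all $u\in\Kc$ and $\tau\le T$,
\[
\eta\sum_{t=1}^\tau\ip{G_{t-1}+\nabla\psi(z_t)}{z_t-u}+V_\tau+D(u,z_\tau)\le\lambda D(u,z_0).
\]
\end{lemma}
\begin{proof}
By step 3 and the three-point identity,
\[
\eta\ip{G_{t-1}+\nabla\psi(z_t)}{z_t-u}=\sum_{j=0}^{\nu(t)}\big(D(u,z_{t-2^j})-D(u,z_t)-D(z_t,z_{t-2^j})\big).
\]
Sum over $t\le\tau$. The last terms add up to $-V_\tau$.
For each fixed $j$, the first two terms telescope to $D(u,z_0)-D(u,z_s)$, where $s$ is the largest multiple of $2^j$ not exceeding $\tau$.
Keep the term $D(u,z_s)$ for $j=0$ and drop the others, which are nonnegative.
\end{proof}

\begin{lemma}\label{lem:error}
Let $\|u\|\le\bar M$ and $\|z_t\|\le\bar M$ for $t\le\tau$, where $\bar M\ge1$. Suppose that
\begin{equation}\label{eq:H}
\sum_{r<\tau}\|\xi_r\|_*^2\le H^2,\qquad \Big\|\sum_{r<\tau}\xi_r\Big\|_*\le H,\qquad \Big|\sum_{r<\tau}\ip{\xi_r}{z_r}\Big|\le H\bar M .
\end{equation}
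Then
\[
\Big|\sum_{t=1}^\tau\ip{F(z_t)-G_{t-1}}{z_t-u}\Big|\le C\Big(\lambda\bar M^2+W_\tau+\lambda H\big(\bar M+\sqrt{W_\tau}\big)\Big).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:G},
\[
F(z_t)-G_{t-1}=Bz_0+B(z_t-z_{t-1})-\sum_{r\in\mathcal C(t-1)}\xi_r/\ell_r .
\]
The first term contributes at most $2\bar M$, because $\|Bz_0\|_*\le1/T$.

For the second term, write $[a|b]=\ip{Bz_a}{z_b}$. Since $B$ is skew-adjoint,
\[
\sum_{t=1}^\tau\ip{B(z_t-z_{t-1})}{z_t-u}=-\sum_{t=1}^\tau[t-1|t]-\ip{B(z_\tau-z_0)}{u},
\]
and for all $a,p,b$,
\[
[a|p]+[p|b]-[a|b]=\ip{B(z_p-z_a)}{z_b-z_p}.
\]
Start with the unit intervals of $[0,\tau]$, and repeatedly merge the two halves of a dyadic interval contained in $[0,\tau]$.
Merging $[a,p]$ and $[p,b]$ changes the sum of the brackets by at most $\frac12\|z_p-z_a\|^2+\frac12\|z_b-z_p\|^2$.
Each interval takes part in at most one merge, and at most $\lambda$ intervals remain.
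Thus the second term contributes at most $W_\tau/2+(\lambda+2)\bar M^2$.

By \eqref{eq:chain}, the contribution of $\xi_r$ is, up to sign,
\[
\frac1{\ell_r}\sum_{r<t\le\min\{r+\ell_r,\tau\}}\ip{\xi_r}{z_t-u}.
\]
We compare it with $\ip{\xi_r}{z_r-u}$. By \eqref{eq:H}, the sum of these comparison terms is at most $2H\bar M$ in absolute value.

If $r+\ell_r>\tau$, then $r\in\mathcal C(\tau)$. There are at most $\lambda$ such indices, and for each the difference is at most $4\bar MH$.

Otherwise the difference is at most $\|\xi_r\|_*\rho_r$, where $\rho_r=\max_{r<t\le r+\ell_r}\|z_t-z_r\|$.
Each interval $[r,t]$ in this maximum splits into at most $\lambda$ dyadic subintervals of the dyadic interval $[r,r+\ell_r]$. Hence
\[
\rho_r^2\le\lambda\sum_{\text{dyadic }[a,b]\subseteq[r,r+\ell_r]}\|z_b-z_a\|^2 .
\]
A dyadic interval lies in at most $\lambda$ of the intervals $[r,r+\ell_r]$, so $\sum_r\rho_r^2\le\lambda^2W_\tau$.
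The Cauchy--Schwarz inequality bounds the sum of these differences by $\lambda H\sqrt{W_\tau}$.
\end{proof}

An additional error of dual norm at most $1/T$ in step 3 is absorbed in the same way as $Bz_0$. This allows for rounding errors, which we do not track further.

Let $M=C_0\lambda^2$, where the absolute constant $C_0$ is fixed in the proof of Theorem~\ref{thm:conv}.
An index $t$ is \emph{regular} if $V_t\le M$ and $\|z_s\|\le M$ for all $s\le t$.
Regularity of $t$ is decided before $g_t$ is drawn.

\begin{definition}\label{def:adm}
An estimator is $\Lambda$-admissible, where $\Lambda\ge1$, if at every regular index, conditionally on the past,
\[
\E\,\xi_t=0,\qquad \E\|\xi_t\|_*^2\le\Lambda\big(D(z_t,z_{t^-})+\ell_t/T\big).
\]
\end{definition}

\begin{theorem}\label{thm:conv}
Suppose that Assumption~\ref{ass} holds and the estimator is $\Lambda$-admissible.
Let $\eta=c_0/(\lambda^5\sqrt\Lambda)$ for a small absolute constant $c_0>0$.
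With probability at least $9/10$, all indices are regular and
\begin{equation}\label{eq:regret}
\sum_{t=1}^T\ip{F(z_t)+\nabla\psi(z_t)}{z_t-u}\le C\lambda^7\sqrt\Lambda\qquad\text{for all }u\in\Kc,\ \|u\|\le5 .
\end{equation}
\end{theorem}
\begin{proof}
Let $\xi'_t=\xi_t$ if $t$ is regular, and $\xi'_t=0$ otherwise. This is a martingale difference sequence.
The intervals $[t^-,t]$ are dyadic and distinct, so \eqref{eq:chain} gives $\E\sum_t\|\xi'_t\|_*^2\le\Lambda(M+\lambda)$.
Apply Markov's inequality, (A5), and Kolmogorov's inequality.
With probability at least $9/10$, the sequence $\xi'$ satisfies \eqref{eq:H} for all $\tau$ simultaneously, with $H=C\sqrt{\lambda\Lambda M}$ and any $\bar M\ge M$.
We work on this event and show by induction that all indices are regular.

Index $0$ is regular. Suppose that $\tau-1$ is regular, so that $\xi_r=\xi'_r$ for $r<\tau$.
By \eqref{eq:G}, $\|G_{\tau-1}\|_*\le3+M+\lambda H\le1/\eta$. Hence (A4) gives $\|z_\tau\|\le CM$.
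By (A3), $W_{\tau-1}\le CMV_{\tau-1}\le CM^2$.
At most $\lambda$ dyadic intervals end at $\tau$, so $W_\tau\le C\lambda M^2$.

The bound of Lemma~\ref{lem:error} is therefore at most $C_1\lambda^5\sqrt\Lambda$, where $C_1$ depends only on $C_0$. We choose $c_0\le1/C_1$.
Combining Lemmas~\ref{lem:energy} and~\ref{lem:error} with (A2) gives, for $\|u\|\le5$,
\begin{equation}\label{eq:boot}
\eta\sum_{t=1}^\tau\ip{F(z_t)+\nabla\psi(z_t)}{z_t-u}+V_\tau+D(u,z_\tau)\le C_2\lambda^2,
\end{equation}
where $C_2$ does not depend on $C_0$.

For $u=z^*$ the sum is nonnegative by (A1), so $V_\tau$ and $D(z^*,z_\tau)$ are at most $C_2\lambda^2$.
By (A3), $\|z_\tau\|\le C(5+C_2\lambda^2)$.
Thus $\tau$ is regular once $C_0$ is large enough in terms of $C_2$ and the constant in (A3).
This completes the induction, and \eqref{eq:boot} with $\tau=T$ gives \eqref{eq:regret}.
\end{proof}

\begin{corollary}\label{cor:LO}
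For a normalized LO problem and $\Lambda=\Oc(\lambda^3)$, there is $T=\tO(1/\epsilon)$ for which $\bar z$ satisfies the inequalities of an $\epsilon$-solution with probability at least $9/10$.
\end{corollary}
\begin{proof}
The left side of \eqref{eq:regret} equals $T\big(q^T\bar z-u^TF(\bar z)\big)$. Choose $T\ge C\lambda^9/\epsilon$.
Then $u=0$ gives $q^T\bar z\le\epsilon$.
Taking $u$ to be $z^*$ plus the $i$th unit vector gives $\bar z^TF(z^*)-F_i(\bar z)\le\epsilon$, and hence $F_i(\bar z)\ge-\epsilon$.
\end{proof}

\section{Anchored Method with Quantum Estimators}\label{sec:quantum}
We use the following consequence of amplitude estimation \cite{BHMT02} and state preparation from QRAM \cite{KP20}.
A vector $w$ can be stored in time nearly linear in its number of nonzeros.
Afterwards, for $\delta\in(0,1]$, we can estimate $f^Tw$ in time $\tO(1/\delta)$ with error at most
\begin{itemize}
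\item $\delta\|w\|_1$, if $\|f\|_\infty\le1$ and the entries of $f$ can be queried;
\item $\delta\|f\|_2\|w\|_2$, if $f$ is stored as well.
\end{itemize}
The procedure may be run in superposition over the choice of $f$.

The phrase ``with high probability'' means with failure probability $2^{-C\lambda}$ for a large constant $C$. For the estimates above this costs a factor $\Oc(\lambda)$.
We analyze the ideal process in which every measured estimate is drawn conditionally on its success.
There are only $2^{\Oc(\lambda)}$ estimates, so the actual process can be coupled to agree with the ideal one with probability at least $0.99$.
Expected running times become worst-case bounds by a cutoff.

\begin{lemma}[\cite{RG15,SZ23}]\label{lem:debias}
Suppose that for every $k\ge0$ we can compute an estimate $\theta_k$ of a number $\theta$, with $|\theta_k-\theta|\le2^{-k}\delta$, in time $2^kQ$.
Then there is a random variable $\hat\theta$ with $\E\hat\theta=\theta$ and $|\hat\theta-\theta|\le4\delta$ that can be sampled, with high probability, in expected time $\Oc(\lambda Q)$.
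\end{lemma}
\begin{proof}
Draw $k\ge1$ with probability $2^{-k}$ and set $\hat\theta=\theta_0+2^k(\theta_k-\theta_{k-1})$.
The expectation telescopes to $\lim_k\E\theta_k=\theta$, and the error is at most $\delta+3\delta$.
Abort if $k>C\lambda$. Each remaining value of $k$ contributes $\Oc(Q)$ to the expected time.
\end{proof}

\subsection{Explicit Iterates}
The first implementation stores all coordinates of $z_t$ and $G_t$.

\begin{theorem}\label{thm:dense}
A quantum algorithm finds an $\epsilon$-solution of a normalized LO problem, with probability at least $2/3$, in time $\tO(N/\epsilon)$.
\end{theorem}
\begin{proof}
At step $t$, store $\Delta=z_t-z_{t^-}$.
By Lemma~\ref{lem:debias}, each coordinate of $B\Delta$ can be estimated without bias, and with error at most $\|\Delta\|_1/\ell_t$, in expected time $\tO(\ell_t)$.
At a regular index, (A3) gives $\|\xi_t\|_\infty^2\le\|\Delta\|_1^2\le CMD(z_t,z_{t^-})$.
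The estimator is thus $\Oc(\lambda^2)$-admissible, and Corollary~\ref{cor:LO} applies.
By \eqref{eq:chain}, the total time is $\tO(N\sum_t\ell_t)=\tO(NT)$.
\end{proof}

\subsection{Implicit Iterates}
For $N>1/\epsilon^2$ we cannot afford to write down the iterates.
We replace $z_t-z_{t^-}$ by a sparse random vector, which the next lemma constructs.

\begin{lemma}\label{lem:sample}
Let $d,s\in\R^N$ with $s>0$, $|d|\le s$, and $\|s\|_1\le2M$.
Suppose that, given $i$ and $\delta\le1/2$, a quantum procedure estimates $d_i$ and $s_i$ with error at most $\delta s_i$ in time $\tO(Q/\delta)$.
Let $K\ge1$ and $0<\sigma\le1/2$.
There is a random vector $\hat d$ with independent coordinates such that
\[
\E\hat d=d,\qquad \sum_i\Var(\hat d_i)\le\frac1K\Big(\sum_i\frac{d_i^2}{s_i}+2\sigma^2M\Big),
\]
and $\hat d\ge0$ if $d=s$.
With high probability, $\hat d$ has $\tO(K)$ nonzeros, satisfies $\|\hat d\|_1=\tO(1)$, and is sampled in expected time $\tO\big(Q(\sqrt{NK}+K/\sigma)\big)$.
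\end{lemma}
\begin{proof}
We first define $\hat d$, independently for each $i$.
Let $\tilde s_i\in[s_i,3s_i]$ be twice an estimate of $s_i$ with $\delta=1/2$, and put $p_i=\min\{1,K\tilde s_i\}$.
By Lemma~\ref{lem:debias}, let $\tilde d_i$ be an unbiased estimate of $d_i$ with error at most $\sigma s_i/\sqrt{\max\{1,K\tilde s_i\}}$.
Let $U_i$ be uniform on $[0,1]$. Set $\hat d_i=\tilde d_i/p_i$ if $U_i\le p_i$, and $\hat d_i=0$ otherwise.

Conditionally on $\tilde s_i$, the mean of $\hat d_i$ is $d_i$, and its variance is
\[
\Big(\frac1{p_i}-1\Big)d_i^2+\frac{\Var(\tilde d_i)}{p_i}\le\frac{d_i^2}{Ks_i}+\frac{\sigma^2s_i}{K}.
\]
If $d=s$, then $\tilde d_i\ge s_i/2$, so $\hat d\ge0$.

Call $i$ marked if $U_i\le3Ks_i$. Only marked coordinates of $\hat d$ can be nonzero.
By the Chernoff bound, with high probability at most $k=C(KM+\lambda)$ indices satisfy $U_i\le9Ks_i$.
Since $|\hat d_i|\le2s_i/p_i\le2s_i+2/K$, the bounds on the support and on $\|\hat d\|_1$ follow.

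It remains to find the marked indices.
Consider the test that computes a fresh estimate $s_i'\in[s_i,3s_i]$ and accepts if $U_i\le3Ks_i'$.
With high probability it accepts a marked index and rejects an index with $U_i>9Ks_i$.
Add $k$ dummy indices that are always accepted.
The acceptance probabilities then sum to a number between $k$ and $2k+1$.
Amplitude amplification \cite{BHMT02} draws an index, with probability proportional to its acceptance probability, using $\Oc(\sqrt{(N+k)/k})$ tests in expectation.
Each draw returns a given marked index with probability $\Omega(1/k)$, so $\Oc(k\lambda)$ draws find all of them with high probability.
This takes time $\tO(Q(\sqrt{NK}+K))$.

We compute $\tilde s_i$ and $\tilde d_i$ only for the distinct indices that were drawn.
The cost for index $i$ is $\tO(Q(1+Ks_i)/\sigma)$, which sums to $\tO(QK/\sigma)$.

The numbers $U_i$ are queried in superposition and are never written down.
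Apers and de Wolf \cite{AW22} show that a quantum algorithm with running time $T'$ and query access to a uniformly random string can be simulated without that string, with the same output distribution, in time $\tO(T')$ using QRAM.
\end{proof}

\begin{theorem}\label{thm:sparse}
A quantum algorithm finds an $\epsilon$-solution of a normalized LO problem, with probability at least $2/3$, in time $\tO(\sqrt N/\epsilon^2+1/\epsilon^3)$.
\end{theorem}
\begin{proof}
\emph{The estimator.}
At step $t$, apply Lemma~\ref{lem:sample} with
\[
d=z_t-z_{t^-},\qquad s=z_t+z_{t^-},\qquad K=\ell_t^2,\qquad \sigma=\tfrac12\sqrt{\ell_t/T}.
\]
Call the result $\hat d_t$ and let $g_t=B\hat d_t$; this product is never formed.
The columns of $B$ have $\ell_\infty$ norm at most one. Hence (A5) and \eqref{eq:chi} give
\[
\E\|\xi_t\|_\infty^2\le C\lambda\,\ell_t^2\sum_i\Var(\hat d_{t,i})\le C\lambda\big(D(z_t,z_{t^-})+M\ell_t/T\big).
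\]
The estimator is therefore $\Oc(\lambda^3)$-admissible, and Corollary~\ref{cor:LO} applies.

\emph{Representation of the iterates.}
Put $\hat z_t=\sum_{r\in\mathcal C(t)}\hat d_r$, so that $G_t=q+B\hat z_t$ and $\|\hat z_t\|_1\le\beta=\tO(1)$.
By \eqref{eq:logstep},
\[
\ln z_t=\ln z_0-\alpha_tq-Bw_t,
\]
where $(\alpha_0,w_0)=0$ and
\[
(\alpha_t,w_t)=\frac1{\nu(t)+1}\Big(\sum_{j=0}^{\nu(t)}(\alpha_{t-2^j},w_{t-2^j})+\eta\,(1,\hat z_{t-1})\Big).
\]
All these vectors are supported on $\tO(\sum_t\ell_t^2)=\tO(T^2)$ coordinates.
Computing them, and storing each difference $w_t-w_{t^-}$ in QRAM, takes total time $\tO(T^3)$.

For $t^-<r\le t$, all anchors of step $r$ have indices in $[t^-,r)$.
Induction on $r$ gives $\|w_r-w_{t^-}\|_1\le\beta(r-t^-)$. In particular,
\[
\|w_t-w_{t^-}\|_1\le\beta\ell_t .
\]

\emph{Evaluating a coordinate.}
Given $i$ and $\delta$, estimate $(B(w_r-w_{r^-}))_i$ with error at most $\delta/(4\lambda)$, for every index $r$ reached so far.
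By the last bound and \eqref{eq:chain}, this takes time $\tO(\sum_r\ell_r/\delta)=\tO(T/\delta)$.
Summing along chains yields every $\ln z_{r,i}$ with error at most $\delta/4$, and thus every $z_{r,i}$ with relative error at most $\delta$.
The hypothesis of Lemma~\ref{lem:sample} therefore holds with $Q=T$.

\emph{Running time.}
Step $t$ takes time $\tO(\sqrt N\,T\ell_t+T^{1.5}\ell_t^{1.5})$.
Since $\ell_t\le T$, the sum over $t$ is $\tO(\sqrt NT^2+T^3)$ by \eqref{eq:chain}.

\emph{Output.}
One evaluation gives coordinate $i$ of all iterates, and hence of $\bar z$.
Apply Lemma~\ref{lem:sample} once more, with $d=s=\bar z$, $K=T^2$, and $\sigma=1/2$.
In time $\tO(\sqrt NT^2+T^3)$ we obtain a sparse vector $\hat z\ge0$ with mean $\bar z$ and total variance $\Oc(M/T^2)$.
By (A5) and Markov's inequality, with probability at least $0.99$ both $\|B(\hat z-\bar z)\|_\infty$ and $|q^T(\hat z-\bar z)|$ are $\Oc(\sqrt{\lambda M}/T)$, which is at most $\epsilon$.
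So $\hat z$ is a $2\epsilon$-solution, and we replace $\epsilon$ by $\epsilon/2$.
\end{proof}

\section{Matching Lower Bound}\label{sec:lower}
We reduce from a search problem, as in \cite{AGGW20}.
The reduction exploits the fact that approximately optimal strategies may need $1/\epsilon^2$ pure strategies in their support \cite{Alt94}.

Let $g$ and $L$ be even.
An instance of \emph{block search} consists of $K$ blocks, each with $L$ rows from $\{-1,1\}^g$.
In each block one row, called marked, has sum $2$, and all other rows have sum $0$.
The task is to find all marked rows.

\begin{lemma}\label{lem:adv}
Block search needs $\Omega(Kg\sqrt L)$ quantum queries.
\end{lemma}
\begin{proof}
It suffices to prove the bound for the parity of the number of blocks whose marked row lies in the first half of the block.
Relate two instances if one arises from the other by flipping a $+1$ in a marked row and a $-1$ in a row in the opposite half of the same block.
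Related instances have different parities, and every instance has $K(\frac g2+1)\frac L2\frac g2$ partners.

A given position differs in at most $\frac L2\frac g2$ partners if it lies in a marked row, and in at most $\frac g2+1$ partners otherwise.
A position at which two related instances differ lies in a marked row in exactly one of them.

The adversary theorem \cite[Theorem~6]{Amb02} gives a lower bound of the order of the number of partners, divided by the square root of the largest product of the two counts at a differing position.
This is $K\big((\frac g2+1)\frac L2\frac g2\big)^{1/2}$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $n\ge4\cdot10^4$ and $0<\epsilon\le1/22$.
A quantum algorithm that finds, with probability at least $2/3$, an $\epsilon$-optimal strategy of the row player in every game with payoffs in $[-1,1]^{n\times n}$ needs
\[
\Omega\big(\min\{\sqrt n/\epsilon^2,\ n/\epsilon,\ n^2\}/\log n\big)
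\]
queries.
\end{theorem}
\begin{proof}
\emph{Parameters.}
Let $K_0$ be the largest power of two not exceeding $n/(2\cdot10^4)$.
Let $g$ be the largest power of two not exceeding $\min\{K_0,1/(11\epsilon)\}$.
Put $K=\min\{K_0,g^2\}$, and let $L$ be the largest even number not exceeding $n/(2K)$.
Then $2\le g\le K\le g^2$ and $L\ge10^4$.
With $\gamma=2/g$ we have $\epsilon\le\gamma/22$. Moreover,
\[
Kg\sqrt L=\Theta(g\sqrt{nK})=\Theta(\min\{\sqrt n/\epsilon^2,\ n/\epsilon,\ n^2\}).
\]

\emph{The game.}
Given an instance of block search, randomly permute the blocks, the rows within each block, and the entries within each row.
Let $h_1,\dots,h_{g-1}$ be the rows of a Hadamard matrix of order $g$ other than its all-one row.
Define $h'_1,\dots,h'_{K-1}$ likewise for order $K$.

The game has the $KL$ data rows and $2(g-1)$ correction rows.
In its first $g$ columns, the data rows contain the instance and the correction rows contain the vectors $\pm h_l$.
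It has $2(K-1)$ further columns, indexed by a sign and by $l\in\{1,\dots,K-1\}$.
In such a column, a data row of block $k$ has entry $(\gamma\pm h'_{l,k})/2$, and a correction row has entry $\gamma/2$.
Duplicating rows and columns makes the game $n\times n$. The row player maximizes.

\emph{The value is at least $\gamma/11$ with probability at least $0.99$.}
Write the average of the $K$ marked rows as $\gamma e+f$, so that $e^Tf=0$.
After the permutations, the marked rows are independent with mean $\gamma e$. Hence $\E\|f\|_2^2\le g/K\le1$, and $\|f\|_2\le10$ with probability at least $0.99$.
In that case $f=\sum_l\phi_lh_l$ with $\sum_l|\phi_l|\le\|f\|_2\le10$.

Spread mass $1/11$ evenly over the marked rows.
Put mass $|\phi_l|/11$ on the correction row $-\operatorname{sign}(\phi_l)h_l$, and split the remaining mass evenly between $h_1$ and $-h_1$.
This strategy earns $\gamma/11$ in the first $g$ columns and $\gamma/2$ in the others.

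\emph{An $\epsilon$-optimal strategy reveals many marked rows.}
Suppose that the value is at least $\gamma/11$ and that $x$ is $\epsilon$-optimal, so that $x$ earns at least $\gamma/22$ in every column.
Averaging over the first $g$ columns shows that $x$ puts mass at least $1/22$ on the marked rows.
Let $p_k$ be the mass of block $k$. The other columns give $|p^Th'_l|\le\gamma$ for all $l$.
By Parseval's identity,
\[
\|p\|_2^2\le1/K+\gamma^2\le5/K .
\]
In each block, guess a row with probability proportional to $x$, or uniformly if $p_k=0$.
Let $r_k\le1$ be the probability that the guess in block $k$ is marked. Then
\[
\frac1{22^2}\le\Big(\sum_kp_kr_k\Big)^2\le\frac5K\sum_kr_k .
\]
So the expected fraction of correct guesses is at least $1/2420$.

\emph{Amplification.}
The value bound holds and the algorithm succeeds with probability at least $1/2$.
Now undo the permutations.
By symmetry, the guess in any fixed block is correct with probability at least $1/4840$, while each particular wrong row is guessed with probability at most $1/(L-1)\le1/9999$.
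After $\Oc(\log n)$ independent repetitions, the most frequent guess is correct in all blocks with probability at least $2/3$.
A query to the game costs $\Oc(1)$ queries to the instance, so Lemma~\ref{lem:adv} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:main}
For $\epsilon$ below an absolute constant, the quantum query complexity of finding an $\epsilon$-solution of a normalized LO problem, and of finding $\epsilon$-optimal strategies in a zero-sum game, is given by \eqref{eq:main}.
For $\epsilon\ge1/N$, the upper bound also holds for time.
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:sparse} if $N\ge1/\epsilon^2$, and Theorem~\ref{thm:dense} if $1/\epsilon\le N<1/\epsilon^2$. Otherwise read the whole input.
The lower bound follows from Theorem~\ref{thm:lower} with $n=\lfloor N/2\rfloor$, since games reduce to normalized LO problems.
\end{proof}

\section{Inexact Feasible QIPM for SDO}\label{sec:sdo}
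Consider symmetric matrices $A_0,\dots,A_m$ of order $n$, with $A_1,\dots,A_m$ linearly independent, and the pair
\[
\min\{\ip{A_0}{X}:\ip{A_i}{X}=b_i,\ X\succeq0\},\qquad
\max\Big\{b^Ty: S=A_0-\sum_{i=1}^my_iA_i\succeq0\Big\}.
\]
We call a feasible pair \emph{$\mu$-centered} if
\[
S\succ0,\qquad X\succeq\mu S^{-1},\qquad \ip XS\le2n\mu .
\]
Every point in the usual small neighborhood of the central path is $\mu$-centered for some $\mu$.
As is customary for feasible methods, we assume that such a starting point is given.

Each iteration rescales the problem at the current point and runs Algorithm~\ref{alg}.
First-order methods have been combined with a central path rescaling in \cite{XF24}.
Classical linear algebra is counted in arithmetic operations.
A symmetric eigendecomposition with inverse polynomial backward error takes $\tO(n^\omega)$ operations \cite{BGKS23}. This accuracy suffices by the remark after Lemma~\ref{lem:error}.

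\subsection{One Iteration}
Let the current pair be $\mu$-centered, with Cholesky factorization $S=RR^T$.
Replace $A_i$ by $R^{-1}A_iR^{-T}$ and $X$ by $X^0=R^TXR/\mu$.
The current pair becomes $(X^0,I)$, with $X^0\succeq I$ and $\tr X^0\le2n$.

Compute a basis $Q_1,\dots,Q_m$ of the span of the scaled matrices $A_1,\dots,A_m$ that is orthonormal for the trace inner product. Write $\Qc y=\sum_iy_iQ_i$.
The linear constraints now read
\[
\Qc^*(X-X^0)=0,\qquad S=I+\Qc y,
\]
and under them $\ip XS=\tr X+\ip{X^0}{\Qc y}$.

Let $\theta=0.6$. For $z=(Z,v)$ with $Z\succeq0$ and $v\in\R^m$, set
\begin{gather*}
F(z)=\big(I/n+\Qc v,\ \Qc^*(X^0/n-Z)\big),\qquad \psi(z)=-\frac\theta{n^2}\ln\det Z,\\
h(z)=\tr(Z\ln Z-Z)+\tfrac12\|v\|_2^2,\qquad z_0=\big(I/(nT),0\big).
\end{gather*}
The norm $\|z\|$ is the trace norm of $Z$ plus $\|v\|_2$.
Its dual is the maximum of the spectral norm and the Euclidean norm.

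\begin{lemma}\label{lem:sdoass}
These data satisfy Assumption~\ref{ass} with $\lambda=\log_2(2nT)$.
\end{lemma}
\begin{proof}
The linear part $B(Z,v)=(\Qc v,-\Qc^*Z)$ is skew-adjoint.
Since $\Qc$ is an isometry into the Frobenius norm, $\|Bz\|_*\le\|z\|$ and $\|q\|_*\le2$.

Let $(X^*,S^*)$, with $S^*=I+\Qc y^*$, be the point of the central path with $X^*S^*=\theta I$.
From $\ip{X^*-X^0}{S^*-I}=0$ and $X^0\succeq I$ we get $\tr X^*+\tr S^*\le\theta n+\tr X^0\le3n$.
Also $\|y^*\|_2\le\tr S^*+\sqrt n$.
Thus $z^*=(X^*,y^*)/n$ has norm at most $4$.
It is a zero of the monotone operator $F+\nabla\psi$, which gives (A1).
Property (A2) follows as in Lemma~\ref{lem:orthant}.

For the matrix part of (A3), replace both matrices by their diagonal parts in an eigenbasis of their difference.
This preserves their traces and the trace norm of their difference.
It does not increase $D$, by the monotonicity of quantum relative entropy.
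So the inequalities follow from Lemma~\ref{lem:orthant}. The Euclidean part is immediate.

The matrix part of step 3 reads $\ln Z_t-\kappa Z_t^{-1}=\Gamma$, where $0<\kappa\le n^{-2}$ and $\Gamma$ is the matrix analogue of the right side of \eqref{eq:logstep}.
The function $s\mapsto\ln s-\kappa/s$ is an increasing bijection from $(0,\infty)$ to $\R$, so $Z_t$ is obtained from an eigendecomposition of $\Gamma$.
An eigenvalue $a$ of $\Gamma$ yields an eigenvalue of $Z_t$ that is at most $\max\{n^{-2},\exp(a+1)\}$.
The function $\tr\exp$ is monotone and convex. Hence, if $\eta\|G_{t-1}\|_*\le1$, then $\tr\exp\Gamma\le3\max_j\tr Z_{t-2^j}$.
The vector $v_t$ is within distance one of the average of its anchors. This proves (A4).
Finally, (A5) holds for each of the two blocks.
\end{proof}

\begin{lemma}\label{lem:halve}
Let $\delta=1/20$, and suppose that the left side of \eqref{eq:regret} is at most $\delta T/n$ for all $u\in\Kc$ with $\|u\|\le5$.
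Then a $\frac12$-centered pair of the scaled problem can be computed from $\bar z$ in $\Oc(mn^2)$ operations.
\end{lemma}
\begin{proof}
Put $(\bar X,\bar y)=n\bar z$, $Y_t=\theta(nZ_t)^{-1}$, and $\bar Y=\frac1T\sum_tY_t$.
The matrix inverse is operator convex, so $\bar X\succeq\theta\bar Y^{-1}$.
For $u=(U,w)$, the hypothesis reads
\[
\frac{\tr\bar X+\ip{X^0}{\Qc\bar y}}n-\theta-\ip U{I+\Qc\bar y-\bar Y}-w^T\Qc^*(X^0-\bar X)\le\delta .
\]
The left side is affine in $u$, and it is nonnegative at $u=z^*$ by (A1).
Taking $u=0$, and then $u=z^*+u'$ with $u'\in\Kc$ and $\|u'\|\le1$, gives
\[
\tr\bar X+\ip{X^0}{\Qc\bar y}\le(\theta+\delta)n,\qquad
I+\Qc\bar y\succeq\bar Y-\delta I,\qquad
\|\Qc^*(X^0-\bar X)\|_2\le\delta .
\]
The matrix $\Delta X=\Qc\Qc^*(X^0-\bar X)$ thus has spectral norm at most $\delta$. Define
\[
X^+=\frac{\bar X+\Delta X+\delta X^0}{1+\delta},\qquad S^+=I+\frac{\Qc\bar y}{1+\delta}.
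\]
This pair satisfies the linear constraints exactly.
Since $X^+\succeq\bar X/(1+\delta)$ and $S^+\succeq\bar Y/(1+\delta)$, we have
\[
X^+\succeq\frac\theta{(1+\delta)^2}(S^+)^{-1}\succeq\tfrac12(S^+)^{-1}.
\]
Finally, $\ip{X^+}{S^+}\le(\theta+\delta)n+\tr\Delta X+\delta\tr X^0\le(\theta+4\delta)n\le n$.
\end{proof}

\subsection{Total Complexity}
\begin{theorem}\label{thm:sdo}
Given a $\mu^0$-centered pair and $\zeta\le\mu^0/2$, a quantum algorithm computes a feasible pair with $\ip XS\le n\zeta$, in explicit classical form, in expected time
\[
\tO\big((m+n)^{\omega-1}n^2\big)\cdot\log(\mu^0/\zeta).
\]
Here $\tO$ hides only factors polylogarithmic in $n$.
\end{theorem}
\begin{proof}
It suffices to bound the cost of halving $\mu$.
Scaling takes $\Oc(mn^\omega)$ operations.
Since $m\le n^2$, forming the Gram matrix, factoring it, and computing $Q_1,\dots,Q_m$ take $\Oc(m^{\omega-1}n^2)$ operations.
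We store in QRAM each matrix $Q_i$, and each vector $f_{ab}=((Q_1)_{ab},\dots,(Q_m)_{ab})$.
Orthonormality gives $\sum_{a,b}\|f_{ab}\|_2^2=m$, and hence $\sum_{a,b}\|f_{ab}\|_2\le n\sqrt m$.

At step $t$ of Algorithm~\ref{alg}, write $z_t-z_{t^-}=(\Delta Z,\Delta v)$.
For all $a\le b$, estimate $(\Qc\Delta v)_{ab}=f_{ab}^T\Delta v$ independently and without bias, with error at most $\|\Delta v\|_2/(\ell_t\sqrt n)$.
By Lemma~\ref{lem:debias}, this takes expected time
\[
\tO\Big(\sum_{a,b}\big(1+\ell_t\sqrt n\,\|f_{ab}\|_2\big)\Big)=\tO\big(n^2+\ell_tn^{1.5}\sqrt m\big).
\]
By the matrix Bernstein inequality \cite{Tro12}, the symmetric error matrix has expected squared spectral norm $\Oc(\lambda\|\Delta v\|_2^2/\ell_t^2)$.

Likewise, estimate each $\ip{Q_i}{\Delta Z}$ without bias, with error at most $\|\Delta Z\|_F/(\ell_t\sqrt m)$. The $m$ estimates take expected time $\tO(\ell_tm^{1.5})$.
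Altogether $\E\|\xi_t\|_*^2\le C\lambda\|z_t-z_{t^-}\|^2$, so the estimator is $\Oc(\lambda^3)$-admissible by (A3).

By Theorem~\ref{thm:conv}, the hypothesis of Lemma~\ref{lem:halve} holds with constant probability for some $T=\tO(n)$.
Each step needs one eigendecomposition. By \eqref{eq:chain}, a run takes time
\[
\tO\big(n^{\omega+1}+n^{2.5}\sqrt m+nm^{1.5}\big)=\tO\big(n^{\omega+1}+mn^2\big).
\]
We check classically whether the resulting pair is $\frac12$-centered, and repeat the run if it is not.
All these costs are $\tO((m+n)^{\omega-1}n^2)$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
Table~\ref{tab} compares the results with earlier bounds.
For normalized LO, the quadratic quantum speedup in the dimension is compatible with the classical dependence $1/\epsilon^2$ on the precision.
Once $\epsilon<1/\sqrt N$, the dependence improves to $1/\epsilon$.
By Theorem~\ref{thm:lower}, both regimes are optimal up to logarithmic factors.

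\begin{table}[ht]
\centering
\begin{tabular}{|l|l|c|}
\hline
Problem & Algorithm & Time, up to logarithmic factors\\
\hline
LO, games & Classical \cite{GK95} & $N/\epsilon^2$\\
 & Classical \cite{CJST19} & $N^2+N^{1.5}/\epsilon$\\
 & Quantum \cite{AG19} & $\sqrt N/\epsilon^3$\\
 & Quantum \cite{BGJST23,GJLW23} & $\sqrt N/\epsilon^{2.5}$\\
 & Theorems~\ref{thm:dense} and~\ref{thm:sparse} & $\min\{\sqrt N/\epsilon^2,\ N/\epsilon\}$\\
 & Lower bound, Theorem~\ref{thm:lower} & $\min\{\sqrt N/\epsilon^2,\ N/\epsilon,\ N^2\}$\\
\hline
Dense SDO & Classical \cite{JKLPS20} & $\sqrt n\,(mn^2+m^\omega+n^\omega)$\\
 & Classical \cite{HJSTZ22} & $\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega}$\\
 & Theorem~\ref{thm:sdo} & $(m+n)^{\omega-1}n^2$\\
\hline
\end{tabular}
\caption{Complexity of LO at precision $\epsilon$, and of SDO per bit of precision.}\label{tab}
\end{table}

For SDO with $m=n$, Theorem~\ref{thm:sdo} gives $n^{\omega+1}$ in place of $n^{3.5}$.
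This is an improvement for every $\omega<2.5$, and it is $n^{3.25+o(1)}$ with the bound $\omega\le9/4$ of \cite{OAI26}.
If $\omega=2$, the running time is almost linear in the input size for all $m\ge n$.
This comparison is with known classical algorithms; we prove no classical lower bound for SDO.

Several questions remain.
The lower bound concerns square problems and explicit solutions, so rectangular problems, or estimating only the optimal value, may be easier.
The time bounds assume QRAM, although the query bounds do not.
The logarithmic factors are large, and we have not tried to reduce them.
Finally, we do not obtain a speedup in time for square LO problems at high precision.

\end{document}
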